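\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}

\title[Double Exponential Growth of Arboreal Fields]{The Double Exponential Growth Conjecture for Arboreal Fields of Polynomials over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the arboreal fields of every postcritically infinite polynomial over a number field have doubly exponential degree. If the polynomial has degree \(d\), the \(n\)-th preimages of any point generate a field of degree at least \(\exp(d^{(1/2-\varepsilon)n})\) for all large \(n\). This confirms, over number fields, a conjecture recorded by Pagano, who proved a singly exponential bound for unicritical polynomials. We assume no Diophantine conjecture and no irreducibility of the iterates. The arithmetic step is a form of Runge's theorem whose height bound is linear in the degree. It shows that the tower above a preimage of degree \(D\) ramifies outside any prescribed finite set within \(\log_d D+O(1)\) levels. We then bound the supports of the resulting inertia elements and select exponentially many that act independently.
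\end{abstract}

\maketitle
\tableofcontents

\part{Introduction and Outline of the Method}

\section{Introduction}

Solving the equations \(f^n(x)=\alpha\) for the successive iterates of a polynomial \(f\) produces a tower of Galois extensions. These towers play the role in arithmetic dynamics that division fields play for elliptic curves, and the first question about them is how fast they grow. The expected answer is that the growth is doubly exponential as soon as one critical point of \(f\) has an infinite orbit. We prove this for every such polynomial and every base point over a number field.

\begin{definition}
Let \(K\) be a field of characteristic zero, and let \(f\in K[x]\) have degree \(d\geq2\). A point of \(\overline K\) is \emph{wandering} if its forward orbit is infinite. The polynomial \(f\) is \emph{postcritically infinite} if some zero of \(f'\) is wandering, and \emph{postcritically finite} otherwise. For \(\alpha\in K\), the \(n\)-th \emph{arboreal field} is \(K_n(f,\alpha)=K(f^{-n}(\alpha))\).
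\end{definition}

\begin{remark}\label{rem:upper}
Passing from level \(n\) to level \(n+1\) requires splitting at most \(d^n\) polynomials of degree \(d\). Hence
\[
 [K_n(f,\alpha):K]\leq(d!)^{(d^n-1)/(d-1)}.
\]
For postcritically finite polynomials the degree can be far smaller. For instance, \([K_n(x^2,\alpha):K]\leq4^n\).
\end{remark}

Our main theorem finds large elementary abelian groups in the Galois groups of these fields. They persist over any base extension, finite or infinite, that ramifies at only finitely many primes.

\begin{theorem}[Large abelian subquotients]\label{thm:main}
Let \(K\) be a number field, let \(f\in K[x]\) be postcritically infinite of degree \(d\geq2\), and let \(\alpha\in K\). Let \(F/K\) be an algebraic extension unramified outside a finite set of places, and let \(\varepsilon>0\). For every sufficiently large \(n\), the group \(\Gal(F_n(f,\alpha)/F)\) has a subquotient isomorphic to \((\Z/p\Z)^R\), where \(p\leq d\) is prime and
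\[
 R\geq d^{(1/2-\varepsilon)n}.
\]
\end{theorem}

The case \(F=K\) gives the growth estimate.

\begin{theorem}[Double exponential growth]\label{thm:growth}
Let \(K\) be a number field, let \(f\in K[x]\) be postcritically infinite of degree \(d\geq2\), and let \(\alpha\in K\). For every \(\varepsilon>0\) and every sufficiently large \(n\),
\[
 [K_n(f,\alpha):K]\geq\exp\bigl(d^{(1/2-\varepsilon)n}\bigr).
\]
\end{theorem}

Together with Remark \ref{rem:upper}, this determines \(\log\log[K_n(f,\alpha):K]\) asymptotically to within a factor of two. The base point may be periodic or lie in a critical orbit, the critical orbits may satisfy any relations, and the polynomials \(f^n(x)-\alpha\) may factor in any way. Specialization extends the bound to transcendental coefficients.

\begin{corollary}[Finitely generated fields]\label{cor:fg}
Theorem \ref{thm:growth} holds for every finitely generated extension \(K\) of \(\Q\).
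\end{corollary}

\subsection{Motivation}

The absolute Galois group of \(K\) acts on the tree of iterated preimages of \(\alpha\). Odoni \cite{Odoni} showed that for the generic polynomial the image is the whole automorphism group of the tree. By analogy with Serre's open image theorem, one expects a large image for an individual polynomial over a number field, unless its dynamics supplies an obstruction. Jones made this precise in degree two \cite[Conjecture~3.11]{Jones}. For a postcritically infinite quadratic polynomial and a base point that is neither periodic nor postcritical, he predicts that the image has finite index.

In higher degree the index can be infinite for further reasons, such as multiple critical points or collisions between critical orbits. These obstructions are not expected to change the order of growth. The resulting prediction needs no list of exceptions, and we take it from Pagano \cite{Pagano}.

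\begin{conjecture}[Double exponential growth conjecture]\label{con:growth}
Let \(f\) be a postcritically infinite polynomial over a number field \(K\), and let \(\alpha\in K\). Then \([K_n(f,\alpha):K]\) grows as a double exponential function of \(n\).
\end{conjecture}

We read this as asking for a lower bound \(\exp(\exp(cn))\) with \(c>0\), and Theorem \ref{thm:growth} gives every \(c<\frac12\log d\). The finite index conjecture would give the sharper rate \(\log d\) in the cases that it covers. We do not obtain that rate.

\subsection{Relation to Earlier Work}

Maximal Galois groups are known for specially chosen polynomials. Stoll \cite{Stoll} treated \(x^2+1\) and infinitely many other quadratic polynomials over \(\Q\), with base point \(0\). Examples of higher degree were constructed by Looper \cite{Looper}, Benedetto and Juul \cite{BJ}, Kadets \cite{Kadets}, and Specter \cite{Specter}. In these constructions, congruences and local conditions on the coefficients force irreducibility and new ramification at each level.

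A second group of results is conditional. Gratton, Nguyen, and Tucker \cite{GNT} derived primitive prime divisors in orbits from the \(abc\) conjecture, and Bridy and Tucker \cite{BT18} derived new ramified primes in preimage fields. Such results lead to finite index theorems for quadratic and cubic polynomials; see \cite{BT19} and the introduction of \cite{Pagano}. Besides \(abc\) or Vojta's conjecture, those theorems assume \emph{eventual stability}, meaning that the number of irreducible factors of \(f^n(x)-\alpha\) is bounded. Jones and Levy \cite{JL} conjectured this for nonperiodic \(\alpha\). Tucker and Zhu \cite{TZ} recently gave a counterexample coming from a power map, and the question is open for postcritically infinite polynomials in general. A proof of Vojta's conjecture has been announced in \cite{OAI}. We use neither that announcement nor eventual stability.

The unconditional results that apply to all postcritically infinite maps are mostly qualitative. Bridy, Ingram, Jones, Juul, Levy, Manes, Rubinstein-Salzedo, and Silverman \cite{BIJ} used Faltings's theorem to prove that infinitely many primes ramify in the tower. Ferraguti, Ostafe, and Zannier \cite{FOZ} showed that the tower is not abelian. For recent work on abelian towers see \cite{FP,JSX}, and for a measure of the size of the image see \cite{LP}.

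The closest quantitative result is Pagano's \cite[Theorem~1.3]{Pagano}. For postcritically infinite polynomials of the form \(x^d-c\) and every base point, he proves \([K_n(f,\alpha):K]\geq\exp(c'n)\) with \(c'>0\), by finding roots of unity in the residue fields above one well-chosen prime. Theorem \ref{thm:growth} gains a full exponential over this bound and removes the restriction to one critical point.

\section{The Strategy of the Proof}\label{sec:strategy}

The proof has three steps. We first prove a uniform version of Runge's theorem. We use it to find ramification a short distance above every vertex of the preimage tree. We then show that many of the corresponding inertia elements act on disjoint parts of the tree. It suffices to treat base points of the following kind.

\begin{definition}
A point \(\alpha\) is \emph{admissible} for \(f\) if it is not periodic and \(\alpha\neq f^j(\gamma)\) for every zero \(\gamma\) of \(f'\) and every \(j\geq1\).
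\end{definition}

For admissible \(\alpha\), the chain rule shows that each \(f^n(x)-\alpha\) is squarefree, and nonperiodicity shows that the sets \(f^{-n}(\alpha)\) are pairwise disjoint. Thus \(T=\bigsqcup_{n\geq0}f^{-n}(\alpha)\) is a rooted tree, with \(f^{-n}(\alpha)\) as its \emph{level} \(n\), and each vertex \(\beta\) has the \(d\) \emph{children} \(f^{-1}(\beta)\). We write \(T_\beta=\bigcup_{k\geq0}f^{-k}(\beta)\) for the subtree above \(\beta\).

\subsection{Ramification above every vertex}

\begin{theorem}[Ramification at logarithmic depth]\label{thm:ramification}
Let \(K\) be a number field, let \(f\in K[x]\) be postcritically infinite of degree \(d\geq2\), let \(\alpha\in K\) be admissible, and let \(\Sigma\) be a finite set of places of \(K\). There is a constant \(C\) with the following property. For every \(\beta\in T\) there is an integer
\[
 1\leq k\leq\log_d[K(\beta):K]+C
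\]
such that \(K(f^{-k}(\beta))/K(\beta)\) is ramified at a finite prime not lying above \(\Sigma\).
\end{theorem}

For one fixed \(\beta\), the existence of some \(k\) follows from \cite{BIJ}. What we need is that \(C\) does not depend on \(\beta\). Since the theorem applies to every vertex, we never have to know how a level splits into Galois orbits.

Let \(P\) be the minimal polynomial of \(\beta\), let \(\gamma\) be a wandering critical point, and let \(\ell\) be a prime dividing the local degree at \(\gamma\). As in \cite{BIJ,BT18}, an absence of ramification forces the numbers \(P(f^k(\gamma))\) to be \(\ell\)-th powers in a fixed number field. At some place, \(\log|f^k(\gamma)|\) is a positive proportion of the height of \(f^k(\gamma)\). The following theorem then limits \(k\).

\begin{theorem}[Uniform Runge estimate]\label{thm:runge}
Let \(\ell\) be a prime, let \(L\) be a number field containing the \(\ell\)-th roots of unity, and let \(w\) be a place of \(L\). Let \(\kappa>0\) and \(B\geq1\), and let \(t\geq1\) be an integer with
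\begin{equation}\label{eq:t}
 \kappa\lfloor\ell^t/2\rfloor\geq(t+1)[L:\Q]+1.
\end{equation}
There is a constant \(C_0=C_0(L,\ell,\kappa,B,t)\) with the following property. Let \(\Delta\geq1\) be an integer, let \(r_1,\ldots,r_t\in L[z]\), and let \(z_0\in L^\times\). Suppose that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item each \(r_i\) is a product of at most \(\Delta\) factors \(1-\ell^2\rho z\), where \(\rho\) is an algebraic integer whose conjugates all have modulus at most \(B\);
\item the classes of \(r_1,\ldots,r_t\) in \(L(z)^\times/L(z)^{\times\ell}\) are linearly independent over \(\Z/\ell\Z\);
\item each \(r_i(z_0)\) is an \(\ell\)-th power in \(L\), and \(\log|z_0|_w\leq-\kappa h(z_0)\).
\end{enumerate}
Then \(h(z_0)\leq C_0\Delta\).
\end{theorem}

The method is Runge's \cite{Runge}, which Bombieri extended to number fields \cite{Bombieri}; see also \cite[Section~9.6]{BG}. Passing to a covering in order to increase the number of points at infinity, as we do by extracting \(t\) roots at once, is a device used by Levin \cite{Levin}. We give a complete proof because we need the bound to be linear in \(\Delta\).

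\subsection{From inertia to degrees}

The use of inertia to produce elements of arboreal Galois groups goes back to Odoni \cite{Odoni}. Theorem \ref{thm:ramification} supplies one such element above each of the \(d^m\) vertices of level \(m\), and all of them are visible by level \(2m+C\). However, the primes involved need not be new at that level, and the element attached to one vertex may move points above many others.

Section \ref{sec:inertia} controls this interference. An inertia element can act on a branch leaving the path from \(\alpha\) to \(\beta\) only where the reduced path meets a set of at most \(2d-2\) points. After finitely many primes are excluded, this happens at an arbitrarily small proportion of the levels. A pigeonhole argument then gives \(d^{(1-\varepsilon)m}\) vertices, up to a constant factor, whose elements do not interfere. Section \ref{sec:proofs} assembles the proofs.

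The method has two limits. The exponent \(\frac12\) arises because a vertex of level \(m\) can have degree \(d^m\), so we may have to climb \(m\) further levels to find ramification. The restriction to polynomials arises from hypothesis (c) of Theorem \ref{thm:runge}. By Silverman's theorem \cite{Silverman93}, a wandering orbit of a rational map cannot approach a nonexceptional point that quickly.

\subsection{Notation and standard facts}

For a place \(v\) of a number field \(L\), the absolute value \(|\cdot|_v\) extends the usual real or \(p\)-adic absolute value of \(\Q\). The height of \(z\in L\) is
\[
 h(z)=\frac1{[L:\Q]}\sum_v[L_v:\Q_v]\log\max\{1,|z|_v\}.
\]
Since \(h(1/z)=h(z)\), every \(z\in L^\times\) satisfies
\begin{equation}\label{eq:liouville}
 \log|z|_v\geq-[L:\Q]\,h(z).
\end{equation}
The \emph{house} \(\|\rho\|\) of an algebraic number is the largest modulus of its conjugates. If \(z\in L\) is a root of a nonzero polynomial over \(\OO_L\) whose coefficients have house at most \(A\), then Cauchy's root bound and the product formula give
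\begin{equation}\label{eq:root}
 h(z)\leq\log(2A).
\end{equation}
We use Siegel's lemma in the following form \cite[Appendix~1]{Lang}.

\begin{lemma}\label{lem:siegel}
For each number field \(L\) there is a constant \(c_L\) with the following property. A system of \(M\geq1\) homogeneous linear equations in \(N\geq2M\) unknowns, with coefficients in \(\OO_L\) of house at most \(A\geq1\), has a nonzero solution in \(\OO_L^N\) whose entries have house at most \(c_LNA\).
\end{lemma}

\part{Diophantine Estimates and Ramification}

\section{A Uniform Runge Estimate over Number Fields}\label{sec:runge}

We keep the notation and hypotheses of Theorem \ref{thm:runge}, and put
\[
 q=\ell^t,\qquad M=\lfloor q/2\rfloor\Delta,\qquad E=2\ell^2B.
\]
The positive constants \(C_1,\ldots,C_5\) depend only on \(L,\ell,B\), and \(t\). Let \(s_i\in1+zL[[z]]\) be the unique series with \(s_i^\ell=r_i\). For \(a\in\{0,\ldots,\ell-1\}^t\), write \(s^a=s_1^{a_1}\cdots s_t^{a_t}\).

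\subsection{The auxiliary function}

The first lemma bounds the coefficients of these \(q\) series.

\begin{lemma}\label{lem:series}
The series \(s^a\) lie in \(\OO_L[[z]]\) and are linearly independent over \(L(z)\). The coefficient of \(z^j\) in \(s^a\) has house at most \(2^{t\Delta}E^j\).
\end{lemma}

\begin{proof}
The rational number \(\binom{1/\ell}{j}\) is integral at every prime other than \(\ell\), and its \(\ell\)-adic valuation is \(-j-v_\ell(j!)\geq-2j\). Hence \((1-\ell^2\rho z)^{1/\ell}\) has algebraic integer coefficients when \(\rho\) is an algebraic integer. By (a), the series \(s^a\in L[[z]]\) is a product of at most \((\ell-1)t\Delta\) series of this form, so it lies in \(\OO_L[[z]]\).

We have \(\bigl|\binom{1/\ell}{j}\bigr|\leq\bigl|\binom{-1/\ell}{j}\bigr|\). Under any complex embedding, each factor is therefore majorized coefficientwise by \((1-\ell^2Bz)^{-1/\ell}\), and \(s^a\) is majorized by \((1-\ell^2Bz)^{-t\Delta}\). The coefficient of \(z^j\) in the last series is
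\[
 \binom{t\Delta+j-1}{j}(\ell^2B)^j\leq2^{t\Delta}E^j.
\]
Finally, (b) and Kummer theory show that \(L(z)(s_1,\ldots,s_t)\) has degree \(q\) over \(L(z)\). The \(q\) series \(s^a\) span this field, so they are linearly independent.
\end{proof}

Next we form a combination of small height that vanishes to high order.

\begin{lemma}\label{lem:auxiliary}
There are polynomials \(A_a\in\OO_L[z]\) of degree less than \(\Delta\), not all zero, whose coefficients have house at most \(e^{C_1\Delta}\), such that
\[
 \sum_aA_a(z)s^a=\sum_{j\geq M}\phi_jz^j,
 \qquad\phi_j\in\OO_L,\qquad\|\phi_j\|\leq e^{C_2\Delta}E^j.
\]
\end{lemma}

\begin{proof}
The vanishing of the first \(M\) coefficients imposes \(M\) linear equations on the \(q\Delta\geq2M\) coefficients of the \(A_a\). By Lemma \ref{lem:series}, the entries of this system lie in \(\OO_L\) and have house at most \(2^{t\Delta}E^M\). Lemma \ref{lem:siegel} gives a nonzero solution of house at most \(c_Lq\Delta\,2^{t\Delta}E^M\leq e^{C_1\Delta}\). Each \(\phi_j\) is a sum of at most \(q\Delta\) algebraic integers of house at most \(e^{C_1\Delta}2^{t\Delta}E^j\), which gives the last bound.
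\end{proof}

Fix these polynomials, and put \(\Psi(z,Y)=\sum_aA_a(z)Y^a\), where \(Y=(Y_1,\ldots,Y_t)\). The next lemma deals with the possibility that \(\Psi\) vanishes at the point under study.

\begin{lemma}\label{lem:norm}
There is a nonzero polynomial \(N\in\OO_L[z]\), with coefficients of house at most \(e^{C_3\Delta}\), such that \(N(z_0)=0\) whenever \(\Psi(z_0,\eta)=0\) for some \(\eta\in L^t\) with \(\eta_i^\ell=r_i(z_0)\) for all \(i\).
\end{lemma}

\begin{proof}
Let \(\zeta\) range over the \(t\)-tuples of \(\ell\)-th roots of unity, acting coordinatewise. The product \(\prod_\zeta\Psi(z,\zeta Y)\) is invariant under this action. It therefore equals \(\Theta(z,Y_1^\ell,\ldots,Y_t^\ell)\) for a polynomial \(\Theta\) over \(\OO_L\). Put
\[
 N(z)=\Theta\bigl(z,r_1(z),\ldots,r_t(z)\bigr)\in\OO_L[z].
\]
The vanishing assertion follows from the factor with \(\zeta=(1,\ldots,1)\). In the domain \(L[[z]]\) we have \(N=\prod_\zeta\sum_a\zeta^aA_as^a\). Each factor is nonzero by Lemma \ref{lem:series}, so \(N\neq0\).

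Fix a complex embedding of \(\overline L\) and a complex number \(z\) with \(|z|=1\). Then \(|r_i(z)|\leq E^\Delta\). If \(y_i^\ell=r_i(z)\), it follows that \(|y^a|\leq E^{t\Delta}\), and
\[
 |N(z)|=\prod_\zeta|\Psi(z,\zeta y)|
 \leq\bigl(q\Delta\,e^{C_1\Delta}E^{t\Delta}\bigr)^q\leq e^{C_3\Delta}.
\]
The coefficients of a polynomial are bounded by its maximum on the unit circle, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:runge}}

\begin{proof}
We may assume that \(\kappa h(z_0)\geq\log(2E)\), since otherwise \(h(z_0)\) is bounded. By (c), we then have \(|z_0|_w\leq1/(2E)\). Every \(\phi\in\OO_L\) satisfies \(|\phi|_w\leq\max\{1,\|\phi\|\}\), so the series of Lemma \ref{lem:series} converge absolutely at \(z_0\) in \(L_w\).

Put \(\eta_i=s_i(z_0)\in L_w\). This is a root of \(X^\ell-r_i(z_0)\), which splits over \(L\) by (c). Hence \(\eta_i\in L\), and \(\xi=\Psi(z_0,\eta)\) belongs to \(L\). If \(\xi=0\), then Lemma \ref{lem:norm} and \eqref{eq:root} give \(h(z_0)\leq C_3\Delta+\log2\), as required.

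Suppose that \(\xi\neq0\). By Lemma \ref{lem:auxiliary},
\[
 |\xi|_w\leq e^{C_2\Delta}\sum_{j\geq M}(E|z_0|_w)^j
 \leq2e^{C_2\Delta}(E|z_0|_w)^M,
\]
and therefore
\begin{equation}\label{eq:small}
 \log|\xi|_w\leq-\kappa\lfloor q/2\rfloor\Delta\,h(z_0)+C_4\Delta.
\end{equation}
To bound the height of \(\xi\), put \(H_v=\max\{1,|z_0|_v\}\). At a finite place we have \(|\eta_i|_v^\ell=|r_i(z_0)|_v\leq H_v^\Delta\), so \(|\xi|_v\leq H_v^{(t+1)\Delta}\). At an infinite place we have \(|\eta_i|_v^\ell\leq(EH_v)^\Delta\), so
\[
 |\xi|_v\leq q\Delta\,e^{C_1\Delta}E^{t\Delta}H_v^{(t+1)\Delta}.
\]
Summing over the places gives
\begin{equation}\label{eq:height}
 h(\xi)\leq(t+1)\Delta\,h(z_0)+C_5\Delta.
\end{equation}
Apply \eqref{eq:liouville} to \(\xi\), insert \eqref{eq:small} and \eqref{eq:height}, and divide by \(\Delta\). We obtain
\[
 \bigl(\kappa\lfloor q/2\rfloor-(t+1)[L:\Q]\bigr)h(z_0)\leq C_4+[L:\Q]C_5.
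\]
The factor in parentheses is at least \(1\) by \eqref{eq:t}, so \(h(z_0)\) is bounded in this case.
\end{proof}

\section{Ramification above Every Vertex}\label{sec:ramification}

Let \(K,f,\alpha,\Sigma\) be as in Theorem \ref{thm:ramification}.

\subsection{Reduction to monic polynomials}

We may replace \(K\) by a finite extension \(K'\), and \(\Sigma\) by the set of places above it. Indeed, \([K'(\beta):K']\leq[K(\beta):K]\), and an extension unramified outside \(\Sigma\) remains so after base change. After such an extension and a linear conjugation, we may assume that \(f\) is monic and has a wandering critical point \(\gamma\in K\). Put \(\gamma_k=f^k(\gamma)\), and write
\begin{equation}\label{eq:taylor}
 f(\gamma+y)=\gamma_1+\sum_{j=e}^d\lambda_jy^j,
 \qquad e\geq2,\quad\lambda_e\neq0.
\end{equation}
Fix a prime \(\ell\mid e\). Enlarging \(\Sigma\) only strengthens the theorem. We may thus assume that \(\Sigma\) contains the infinite places, that \(\alpha\), \(\gamma\), and the coefficients of \(f\) are integral outside \(\Sigma\), and that \(\lambda_e\) is a unit outside \(\Sigma\).

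\subsection{A criterion for ramification}

For \(\beta\in T\), let \(P_\beta\in K[x]\) be its monic minimal polynomial. Its roots lie in \(T\), so admissibility gives \(P_\beta(\gamma_k)\neq0\) for \(k\geq1\). The following Newton polygon argument is standard; compare \cite{BIJ,BT18}. We phrase it in terms of \(P_\beta\) so that the condition to be checked lies in the fixed field \(K\).

\begin{lemma}\label{lem:criterion}
Let \(\beta\in T\) and \(k\geq1\). Let \(\pp\notin\Sigma\) be a prime of \(K\) such that \(\ell\nmid v_\pp(P_\beta(\gamma_k))\). Then \(K(f^{-k}(\beta))/K(\beta)\) is ramified at a prime above \(\pp\).
\end{lemma}

\begin{proof}
Since \(P_\beta(\gamma_k)=(P_\beta\circ f^{k-1})(\gamma_1)\), some monic irreducible factor \(Q\in K[x]\) of \(P_\beta\circ f^{k-1}\) satisfies \(\ell\nmid v_\pp(Q(\gamma_1))\). The map \(f^{k-1}\) sends each root of \(Q\) to a conjugate of \(\beta\). Conjugating, we find a root \(u\) of \(Q\) with \(f^{k-1}(u)=\beta\).

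The number \(Q(\gamma_1)\) is the norm of \(\gamma_1-u\) from \(K(u)\) to \(K\). Its valuation at \(\pp\) is therefore an integer combination of the normalized valuations \(v_\qq(\gamma_1-u)\), where \(\qq\) ranges over the primes of \(K(u)\) above \(\pp\). Choose \(\qq\) such that \(\nu=v_\qq(\gamma_1-u)\) is not divisible by \(\ell\). Both \(\gamma_1\) and \(u\) are integral at \(\qq\), so \(\nu>0\).

By \eqref{eq:taylor}, the Newton polygon of \(f(\gamma+y)-u\) at \(\qq\) begins with the segment from \((0,\nu)\) to \((e,0)\). This polynomial thus has a root \(y\) of valuation \(\nu/e\notin\Z\), and \(K(\gamma+y)/K(u)\) is ramified above \(\qq\). The lemma follows from the inclusions
\[
 K(\beta)\subseteq K(u)\subseteq K(\gamma+y)\subseteq K(f^{-k}(\beta)).\qedhere
\]
\end{proof}

\subsection{Backward orbits and the critical orbit}

The next lemma supplies the size conditions of Theorem \ref{thm:runge}. The whole tree is bounded at every place, while the critical orbit escapes at one of them.

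\begin{lemma}\label{lem:sizes}
There are an integer \(b\geq1\) and a real number \(B\geq1\) such that \(b\rho\) is an algebraic integer of house at most \(B\) for every \(\rho\in T\). There are also a place \(w\) of \(K\) and constants \(c_1,c_2>0\) such that, for all large \(k\),
\[
 \log|\gamma_k|_w\geq c_1d^k,\qquad h(\gamma_k)\leq c_2d^k.
\]
\end{lemma}

\begin{proof}
Write \(f=x^d+\sum_{i<d}f_ix^i\). Put
\[
 U_v=\max\{1,|\alpha|_v,|f_0|_v,\ldots,|f_{d-1}|_v\}
 \quad\text{or}\quad
 U_v=4+|\alpha|_v+2\sum_{i<d}|f_i|_v,
\]
according as \(v\) is finite or infinite. Then \(U_v=1\) for almost all \(v\). Let \(x\in\overline{K_v}\) satisfy \(|x|_v>U_v\). If \(v\) is finite, then \(|f(x)|_v=|x|_v^d\). If \(v\) is infinite, then \(|f(x)|_v\geq|x|_v^d/2\). In both cases the region \(|x|_v>U_v\) is forward invariant and does not contain \(\alpha\). It therefore contains no point of \(T\), under any embedding over \(K\). For the first assertion, choose \(b\) with \(|b|_vU_v\leq1\) at every finite place, and let \(B\) be the maximum of \(bU_v\) over the infinite places.

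The orbit of \(\gamma\) is an infinite subset of \(K\), so its height is unbounded by Northcott's theorem. Hence \(|\gamma_{k_0}|_w>U_w\) for some \(k_0\) and \(w\). For \(k\geq k_0\), we have \(|\gamma_{k+1}|_w=|\gamma_k|_w^d\) and \(|\gamma_k|_w>1\) if \(w\) is finite. If \(w\) is infinite, we have \(|\gamma_{k+1}|_w/2\geq(|\gamma_k|_w/2)^d\) and \(|\gamma_k|_w>4\). Either recursion gives the lower bound. The upper bound follows by iterating \(h(f(x))\leq d\,h(x)+O(1)\).
\end{proof}

\subsection{Proof of Theorem \ref{thm:ramification}}

\begin{proof}
\emph{Step 1: data independent of the vertex.}
The classes in \(K^\times/K^{\times\ell}\) whose valuations outside \(\Sigma\) are all divisible by \(\ell\) form a finite group. This follows from the finiteness of the class group and the finite generation of the \(\Sigma\)-units. Let \(L\) be obtained from \(K\) by adjoining the \(\ell\)-th roots of unity and an \(\ell\)-th root of one representative of each such class.

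Take \(b,B,w,c_1,c_2\) from Lemma \ref{lem:sizes}, and extend \(w\) to \(L\). There is \(k_1\geq1\) such that, for \(k\geq k_1\), the point \(z_k=1/(\ell^2b\gamma_k)\) is defined and satisfies \(\log|z_k|_w\leq-c_1d^k/2\) and \(h(z_k)\leq2c_2d^k\). Put \(\kappa=c_1/(4c_2)\). Using \eqref{eq:liouville}, we obtain
\begin{equation}\label{eq:zk}
 \log|z_k|_w\leq-\kappa h(z_k),\qquad
 h(z_k)\geq\frac{c_1d^k}{2[L:\Q]}\qquad(k\geq k_1).
\end{equation}
Choose \(t\) satisfying \eqref{eq:t}, and let \(C_0\) be the constant of Theorem \ref{thm:runge}.

\emph{Step 2: the polynomials attached to a vertex.}
Let \(\beta\) have level \(m\), and put \(D=[K(\beta):K]\). For \(0\leq i\leq t\), let \(G_i=P_\beta\circ f^i\). This polynomial is monic of degree \(Dd^i\) and divides \(f^{m+i}(x)-\alpha\). By admissibility, \(G_0,\ldots,G_t\) are squarefree and pairwise coprime. For \(1\leq i\leq t\), put
\[
 R_i=G_i\,G_{i-1}^{(\ell-1)d},
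\]
which has degree \(\ell Dd^i\). The \(R_i\) are independent modulo \(\ell\)-th powers in \(L(x)^\times\). Indeed, let \(a\in\{0,\ldots,\ell-1\}^t\) be nonzero, and let \(i\) be the largest index with \(a_i\neq0\). Then \(\prod_jR_j^{a_j}\) vanishes to order exactly \(a_i\) at the roots of \(G_i\).

Define
\[
 r_i(z)=(\ell^2bz)^{\ell Dd^i}R_i\Bigl(\frac1{\ell^2bz}\Bigr)
 =\prod_\rho\bigl(1-\ell^2(b\rho)z\bigr),
\]
where \(\rho\) ranges over the roots of \(R_i\) with multiplicity. These roots lie in \(T\), so hypothesis (a) of Theorem \ref{thm:runge} holds with \(\Delta=\ell d^tD\). The isomorphism \(L(x)\to L(z)\) given by \(x\mapsto1/(\ell^2bz)\) carries \(R_i\) to \(r_i\) times an \(\ell\)-th power. Hence (b) holds as well.

\emph{Step 3: the bound on the depth.}
Let \(k\geq k_1\), and suppose that
\begin{equation}\label{eq:powers}
 \ell\mid v_\pp\bigl(P_\beta(\gamma_{k+i})\bigr)
 \quad\text{for all }\pp\notin\Sigma\text{ and }0\leq i\leq t.
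\end{equation}
By the choice of \(L\), each \(G_i(\gamma_k)=P_\beta(\gamma_{k+i})\) is an \(\ell\)-th power in \(L\), and hence so is each \(r_i(z_k)\). Together with \eqref{eq:zk}, this verifies (c) for the point \(z_k\). Theorem \ref{thm:runge} gives
\[
 \frac{c_1d^k}{2[L:\Q]}\leq h(z_k)\leq C_0\ell d^tD.
\]
Thus \(k\leq\log_dD+C'\), where \(C'\) is independent of \(\beta\). We may take \(C'\geq k_1\).

Now let \(k\) be the least integer greater than \(\log_dD+C'\). Then \eqref{eq:powers} fails for some \(\pp\) and \(i\), and Lemma \ref{lem:criterion} gives the required ramification at depth \(k+i\leq\log_dD+C'+t+1\).
\end{proof}

\part{Independent Inertia Elements and the Growth of Degrees}

\section{Supports of Inertia Elements in the Preimage Tree}\label{sec:inertia}

In this section, \(K\) is a number field, \(f\in K[x]\) is monic of degree \(d\geq2\), and \(\alpha\in K\) is admissible. If \(\beta\) has level \(m\), its ancestor at level \(j\leq m\) is \(\beta_j=f^{m-j}(\beta)\). For distinct \(\beta,\beta'\) of level \(m\), let \(j(\beta,\beta')\in\{0,\ldots,m-1\}\) be the largest \(j\) with \(\beta_j=\beta'_j\).

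\subsection{The reduced critical orbits}

Let \(v\) be a finite place of \(\overline K\) at which \(\alpha\) and the coefficients of \(f\) are integral and \(d\) is a unit. Let \(I_v\subseteq\Gal(\overline K/K)\) be its inertia group, and denote reduction at \(v\) by a bar. The vertices of \(T\) and the zeros of \(f'\) are integral at \(v\), and the zeros of \(\overline f'\) are exactly the reductions of the zeros of \(f'\).

Let \(\Pi\) be the union of the forward orbits of the zeros of \(\overline f'\), including these zeros. The residue field is algebraic over a finite field, so \(\Pi\) is finite. Call an element of the residue field a \emph{junction} if it is a critical value of \(\overline f\) or has at least two distinct preimages in \(\Pi\). Although \(\Pi\) may be large, the number of junctions is bounded independently of \(v\).

\begin{lemma}\label{lem:junctions}
There are at most \(2d-2\) junctions.
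\end{lemma}

\begin{proof}
There are at most \(d-1\) critical values. Since \(\overline f\) maps the finite set \(\Pi\) into itself,
\[
 \sum_{x\in\Pi}\Bigl(\#\bigl(\overline f^{-1}(x)\cap\Pi\bigr)-1\Bigr)=0.
\]
Every term is at least \(-1\), and a term can be negative only if \(x\) is a zero of \(\overline f'\). Hence at most \(d-1\) terms are positive.
\end{proof}

Inertia acts trivially along any path whose reduction avoids the critical points.

\begin{lemma}\label{lem:unramified-path}
Let \(\tau\in I_v\) fix \(y\in T\), and let \(y'\in f^{-k}(y)\). If none of \(y',f(y'),\ldots,f^{k-1}(y')\) reduces to a zero of \(\overline f'\), then \(\tau\) fixes \(y'\).
\end{lemma}

\begin{proof}
By induction it suffices to treat \(k=1\). The points \(y'\) and \(\tau y'\) are roots of \(f(x)-y\) with the same reduction. That reduction is a simple root of \(\overline f(x)-\overline y\), so \(\tau y'=y'\).
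\end{proof}

We can now locate the branches on which an inertia element may act.

\begin{lemma}[Sparse support]\label{lem:support}
Let \(r\geq1\), and suppose that \(\overline f^{\,i}(\overline\alpha)\neq\overline\alpha\) for \(1\leq i\leq r\). Let \(\beta\) have level \(m\), and let \(\tau\in I_v\) fix \(\beta\) and act nontrivially on \(T_\beta\). There is a set \(J\subseteq\{0,\ldots,m-1\}\) with
\[
 \#J\leq(2d-2)\Bigl(\frac mr+1\Bigr)
\]
such that \(\tau\) fixes \(T_{\beta'}\) pointwise whenever \(\beta'\neq\beta\) has level \(m\) and \(j(\beta,\beta')\notin J\).
\end{lemma}

\begin{proof}
Let \(J\) be the set of \(j<m\) for which \(\overline\beta_j\) is a junction. If \(\overline\beta_j=\overline\beta_{j'}\) with \(j<j'\), then applying \(\overline f^{\,j'}\) gives \(\overline f^{\,j'-j}(\overline\alpha)=\overline\alpha\), so \(j'-j>r\). Each junction therefore occurs at most \(m/r+1\) times, and Lemma \ref{lem:junctions} gives the bound on \(\#J\).

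Since \(\tau\) moves a point of \(T_\beta\), Lemma \ref{lem:unramified-path} shows that some vertex of \(T_\beta\) reduces to a zero of \(\overline f'\). Consequently \(\overline\beta_j\in\Pi\) for every \(0\leq j\leq m\).

Suppose that \(j=j(\beta,\beta')\notin J\), and put \(y=\beta'_{j+1}\). Then \(y\) and \(\beta_{j+1}\) are distinct children of \(\beta_j\). Their reductions are distinct, because \(\overline\beta_j\) is not a critical value. As \(\overline\beta_j\) is not a junction, \(\overline\beta_{j+1}\) is its only preimage in \(\Pi\). Hence \(\overline y\notin\Pi\), and no vertex of \(T_y\) reduces to a zero of \(\overline f'\). Since \(\tau\) fixes \(\beta_j\), Lemma \ref{lem:unramified-path} shows that it fixes \(T_y\) pointwise. This subtree contains \(T_{\beta'}\).
\end{proof}

\subsection{Selecting independent vertices}

The sets \(J\) vary with the vertex. The next lemma shows that, because they are small, many vertices can be chosen whose paths separate only at levels outside these sets.

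\begin{lemma}\label{lem:selection}
Let \(s\geq0\) and \(0<\theta<1\). Suppose that each vertex \(\beta\) of level \(m\) is assigned a set \(J_\beta\subseteq\{0,\ldots,m-1\}\) with \(\#J_\beta\leq s\). There is a set \(V\) of vertices of level \(m\) with
\[
 \#V\geq\theta^s\Bigl(\frac d{1+d\theta}\Bigr)^m
\]
such that \(j(\beta,\beta')\notin J_\beta\) for all distinct \(\beta,\beta'\in V\).
\end{lemma}

\begin{proof}
Number the children of every vertex from \(1\) to \(d\). A vertex \(\beta\) of level \(m\) corresponds to the word \((x_0,\ldots,x_{m-1})\), where \(x_j\) is the number of \(\beta_{j+1}\). The first position at which the words of \(\beta\) and \(\beta'\) differ is \(j(\beta,\beta')\).

Sort the \(d^m\) vertices into classes according to the pair \(\bigl(J_\beta,(x_j)_{j\in J_\beta}\bigr)\). The number of classes is at most
\[
 \sum_{0\leq i\leq s}\binom mi d^i
 \leq\theta^{-s}\sum_{i=0}^m\binom mi(d\theta)^i
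 =\theta^{-s}(1+d\theta)^m.
\]
Let \(V\) be a largest class. Two words in \(V\) agree at all positions in their common set \(J_\beta\), so their first difference lies outside it.
\end{proof}

\section{Growth of Arboreal Fields over Number Fields}\label{sec:proofs}

It remains to arrange admissibility and combine the preceding results.

\begin{lemma}\label{lem:admissible}
If \(f\) is postcritically infinite, then every \(\alpha\in\overline K\) has an admissible iterated preimage.
\end{lemma}

\begin{proof}
Suppose first that \(\alpha\) is periodic. It has exactly one periodic preimage \(\beta\). If this were its only preimage, then \(f(x)-\alpha\) would be a constant multiple of \((x-\beta)^d\). The only zero of \(f'\) would then be periodic, contrary to the hypothesis. We may thus replace \(\alpha\) by a nonperiodic preimage.

Now let \(\alpha\) be nonperiodic. Its iterated preimages are nonperiodic, and each critical orbit passes through \(\alpha\) at most once. Choose \(j\) such that no critical orbit reaches \(\alpha\) after time \(j\). Every point of \(f^{-j}(\alpha)\) is admissible.
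\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
We may assume that \(\varepsilon<1/2\). We will find the required subquotient with
\begin{equation}\label{eq:goal}
 R\geq c\,d^{(1-\varepsilon)n/2}
\end{equation}
for all large \(n\), where \(c>0\) is independent of \(n\). This implies the stated bound.

\emph{Step 1: reductions.}
Choose an admissible \(\alpha'\in f^{-j}(\alpha)\) by Lemma \ref{lem:admissible}. Let \(K'/K\) be a finite extension containing \(\alpha'\) over which \(f\) is linearly conjugate to a monic polynomial, and put \(F'=FK'\). Then \(F'/K'\) is unramified outside a finite set, and \(\Gal(F'_{n-j}(f,\alpha')/F')\) is a subquotient of \(\Gal(F_n(f,\alpha)/F)\). The shift by \(j\) changes only the constant in \eqref{eq:goal}. We may therefore assume that \(f\) is monic and \(\alpha\) is admissible.

\emph{Step 2: the excluded primes.}
Choose \(0<\theta<1\), and then an integer \(r\geq1\), such that
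\[
 1+d\theta\leq d^{\varepsilon/2},\qquad
 \theta^{-(2d-2)/r}\leq d^{\varepsilon/2}.
\]
Let \(\Sigma\) be a finite set of places of \(K\), containing the infinite places, outside which the following hold: \(F/K\) is unramified, \(\alpha\) and the coefficients of \(f\) are integral, and the nonzero numbers \(d\) and \(f^i(\alpha)-\alpha\), for \(1\leq i\leq r\), are units. Let \(C\) be a positive integer for which Theorem \ref{thm:ramification} holds with this \(\Sigma\). For large \(n\), put \(m=\lfloor(n-C)/2\rfloor\).

\emph{Step 3: one inertia element for each vertex.}
Let \(\beta\) have level \(m\). Since \([K(\beta):K]\leq d^m\), Theorem \ref{thm:ramification} gives \(k\leq m+C\), a finite place \(v\) of \(\overline K\) not above \(\Sigma\), and an element \(\tau_\beta\in I_v\) that fixes \(\beta\) and moves a point of \(f^{-k}(\beta)\). As \(m+k\leq n\), this element acts nontrivially on
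\[
 X_\beta=f^{-(n-m)}(\beta)\subseteq f^{-n}(\alpha).
\]
It fixes \(F\) pointwise, because \(F/K\) is unramified outside \(\Sigma\). By the choice of \(\Sigma\), Lemma \ref{lem:support} applies to \(\tau_\beta\) and gives a set \(J_\beta\) of size at most \(s=(2d-2)(m/r+1)\).

\emph{Step 4: independence.}
Let \(V\) be the set given by Lemma \ref{lem:selection}. Our choice of \(\theta\) and \(r\) gives
\[
 \#V\geq\theta^{2d-2}d^{(1-\varepsilon)m}.
\]
For distinct \(\beta,\beta'\in V\), the element \(\tau_\beta\) fixes \(X_{\beta'}\) pointwise. The elements \(\tau_\beta\), for \(\beta\in V\), therefore preserve \(\bigsqcup_{\beta\in V}X_\beta\) and induce nontrivial permutations of it with pairwise disjoint supports. These permutations generate a direct product of \(\#V\) nontrivial cyclic groups, and this product is a subquotient of \(\Gal(F_n(f,\alpha)/F)\).

The automorphism group of the first \(n\) levels of \(T\) has order a power of \(d!\). Thus each cyclic factor has order divisible by a prime \(p\leq d\), and one such prime occurs for at least \(\#V/d\) factors. This gives a subquotient \((\Z/p\Z)^R\) with \(R\geq\#V/d\), which proves \eqref{eq:goal}.
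\end{proof}

\subsection{Consequences for degrees}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Apply Theorem \ref{thm:main} with \(F=K\) and with \(\varepsilon/2\) in place of \(\varepsilon\). For large \(n\),
\[
 \log[K_n(f,\alpha):K]\geq(\log2)\,d^{(1/2-\varepsilon/2)n}\geq d^{(1/2-\varepsilon)n}.\qedhere
\]
\end{proof}

For the corollary we use the specialization lemma of Ghioca and Xie \cite[Lemma~3.3]{GX}, in the form stated in \cite[Lemma~8.1]{Mishra}. Let \(U\) be a geometrically integral variety over a number field. Suppose that a family of rational maps of constant degree at least two and a marked point are defined over \(U\), and that the marked point is wandering on the generic fiber. The lemma asserts that it is wandering on the fiber over some closed point of \(U\).

\begin{proof}[Proof of Corollary \ref{cor:fg}]
A finite extension of \(K\) can only decrease the degrees in question. We may therefore assume that \(f\) is monic and has a wandering critical point \(\gamma\in K\). Write \(K\) as the function field of a smooth geometrically integral affine variety \(U=\operatorname{Spec}A\) over a number field, where \(A\) contains \(\alpha\), \(\gamma\), and the coefficients of \(f\). The specialization lemma gives a maximal ideal \(\mathfrak m\) of \(A\) such that the specialization \(\gamma_0\) is wandering for \(f_0\). Thus \(f_0\) is a postcritically infinite polynomial of degree \(d\) over the number field \(k=A/\mathfrak m\).

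Let \(A'\) be the integral closure of \(A\) in \(K_n(f,\alpha)\), and let \(\mathfrak m'\) be a maximal ideal above \(\mathfrak m\). The monic polynomial \(f^n(x)-\alpha\) splits over \(A'\), so \(A'/\mathfrak m'\) contains \(k_n(f_0,\alpha_0)\). Since \(A\) is integrally closed, the residue extension is Galois and its group is a quotient of the decomposition group of \(\mathfrak m'\) \cite[Chapter~VII, Section~2]{Lang}. Hence
\[
 [K_n(f,\alpha):K]\geq[k_n(f_0,\alpha_0):k],
\]
and Theorem \ref{thm:growth} applies to the right side.
\end{proof}

\end{document}
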